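\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\tet}{\vartheta}
\newcommand{\p}{\partial}
\newcommand{\cA}{{\cal A}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cK}{{\cal K}}
\newcommand{\hO}{\hat\Omega}

\begin{document}

\begin{center}
{\Large\bf THE THREE-LOOP SUPERSTRING MEASURE}\\[3mm]
{\large\bf A Closed Formula, and the Cosmological Constant in Genus 3 and 4}\\[4mm]
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The genus 3 chiral superstring measure, defined by integrating out the odd
moduli at fixed super period matrix, is determined in closed form for every
even spin structure, up to one overall constant. It is the sum of the known
holomorphic Ansatz and an explicit term with a pole on the hyperelliptic
locus. Both are built from classical invariants of the fourth derivatives of
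$\ln\tet[\delta]$. Previously, the measure had been derived only up to three
unknown coefficients. The proof shows that the measure is fixed by its leading
term at three Neveu-Schwarz nodes, and computes that term. The GSO sum is then
shown to vanish in genus 4, where the super period matrix no longer defines a
projection. In genus 3 and 4 the hyperelliptic locus produces no contact term,
so that the Type II and heterotic vacuum amplitudes vanish for every smooth
infrared cutoff defined by the super period matrix.
\end{abstract}

\section{Introduction}

In \cite{DP}, D'Hoker and Phong evaluated the genus 2 chiral measure of the RNS
superstring as $\tet[\delta]^4\,\Xi_6[\delta]/(16\pi^6\Psi_{10})$ times
$\prod d\Omega_{IJ}$, and showed that its sum over the even spin structures
$\delta$ vanishes. For genus 3, a holomorphic Ansatz was proposed in \cite{CDG}
and extended to higher genus in \cite{Gr,SM}. Witten \cite{W15} showed, however,
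that the true genus 3 measure has a pole on the hyperelliptic locus, and thus
differs from the Ansatz. The strongest result to date is due to
Dunin-Barkowski, Fedorov and Sleptsov \cite{DFS}. They proved, with computer
assistance, that the measure is a linear combination of three invariants of
nets of quadrics. The coefficients were left as a conjecture, and so was part
of the translation into $\tet$-functions. The genus 3 sum over $\delta$ is known
to vanish away from the hyperelliptic locus \cite{W15,DFS}. In genus 4, the
super period matrix leaves the Jacobian locus \cite{CV,FKP1,DN}, and we know of
pointwise vanishing results only for the Ansatz \cite{Gr,SM}.

\medskip

Our main result is a closed formula for the genus 3 measure,
\begin{equation}
\label{main}
\begin{split}
d\mu[\delta](\Omega)&=\kappa\,\frac{\Xi[\delta](\Omega)}{\Psi_{18}(\Omega)^{1/2}}
\prod_{I\le J}d\Omega_{IJ},\\[1mm]
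\Xi[\delta]&=\tet[\delta]^8\,\cA
+2^{44}\,\frac{\tet[\delta]^{40}\;\cD\,(\cD^2+18\,\cB)}{\Psi_{18}^{\,2}} .
\end{split}
\end{equation}
Here $\Psi_{18}$ is the product of the 36 even $\tet$-constants, and
$\kappa\ne0$ is a normalization constant, independent of $\delta$ and $\Omega$,
which we do not fix. The quantities $\cA$, $\cD$, $\cB$ are polynomials of
degrees 3, 6, 12 in the symmetric tensor
\begin{equation}
\label{S}
S_{IJKL}=\frac1{(2\pi i)^4}\,
\p_I\p_J\p_K\p_L\ln\tet[\delta](z,\Omega)\Big|_{z=0}.
\end{equation}
If $S$ is viewed as a ternary quartic, then $\cA$ is its cubic invariant, $\cD$
is its catalecticant, and $\cB$ is the cubic invariant of its Clebsch
covariant. They are written out in \S2.2. The first term of $\Xi[\delta]$ is a
multiple of the Ansatz of \cite{CDG}, and its genus 2 analogue is a multiple of
$\tet[\delta]^4\Xi_6[\delta]$. The second term is the correction which the
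Ansatz misses.

\medskip

Our second result concerns the cosmological constant. Let $\psi[\delta]$ be the
chiral measure on supermoduli space, $\zeta$ the odd moduli, and $\hO$ the super
period matrix. In genus 4, away from the zeros of the $\tet$-constants, take as
even moduli any nine functions of $\hO$ which restrict to local coordinates on
the Jacobian locus. Then, for {\sl every} holomorphic function $F$,
\begin{equation}
\label{four}
\sum_\delta\int d^6\zeta\ \psi[\delta]\,F(\hO)=0 .
\end{equation}
In particular, the four-loop chiral vacuum amplitude vanishes pointwise at all
values of the loop momenta. Next, in genus $h=3$ or $4$, let $\rho$ be a smooth
modular invariant function on Siegel space, whose support is compact modulo
$Sp(2h,{\bf Z})$ and contains no reducible period matrix. We show that
\begin{equation}
\label{cutoff}
\sum_{\delta,\tilde\delta}\int\psi[\delta]\ \overline{\psi[\tilde\delta]}\
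\Big(\frac{\rho}{(\det{\rm Im}\,\Omega)^{5}}\Big)\big(\hO,\overline{\hO}\big)=0,
\end{equation}
and likewise for the heterotic string. The domain of integration includes the
hyperelliptic locus. We do not study the boundary terms by which another
infrared prescription, such as that of \cite{W12}, may differ from
(\ref{cutoff}).

\subsection{The Starting Point}

The measure $\psi[\delta]$ is the super Mumford form \cite{Vor,W13}, written in
the frame of normalized superholomorphic differentials. The chiral vacuum
amplitude at loop momenta $p_I$ is $\psi[\delta]\exp(i\pi p_I\hO_{IJ}p_J)$. In
genus 3, the form $d\mu[\delta]$ is by definition the integral of
$\psi[\delta]$ over the four odd moduli at fixed $\hO=\Omega$. Odd spin
structures do not contribute to the vacuum amplitude and will not be
considered. We use four known properties of $\psi[\delta]$.

\medskip
{\bf (P1)} Under $Sp(2h,{\bf Z})$, the matrix $\hO$ transforms as an ordinary
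period matrix, and $\psi[\tilde\delta]=\det(C\hO+D)^{-5}\psi[\delta]$
\cite{W13}.

\medskip
{\bf (P2)} Both $\psi[\delta]$ and $\hO$ are holomorphic where
$\tet[\delta]\neq0$. Near a zero of $\tet[\delta]$, there is an even
holomorphic function $f$ such that $f^{-10}\psi[\delta]$ and $f\hO$ are
holomorphic \cite[\S4]{FKP1}.

\medskip
{\bf (P3)} Near a generic surface on which the cycle $A_h$ is pinched, all
entries of $\hO$ other than $\hO_{hh}$ are holomorphic. The boundary divisor
has the local equation $\hat t=e^{i\pi\hO_{hh}}$ for a Neveu-Schwarz (NS) node,
and $\hat q=e^{2\pi i\hO_{hh}}$ for a Ramond node \cite[\S3]{FKP3}. The pole of
$\psi[\delta]$ is of the form $d\hat t/\hat t^2$ in the first case and
$d\hat q/\hat q$ in the second \cite[Theorem B]{FKP2}.

\medskip
{\bf (P4)} Let $h=3$, $\delta=0$, and let all three
$\hat t_I=e^{i\pi\hO_{II}}$ tend to $0$. The surface becomes a super sphere with
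six points $(z_a|\theta_a)$, glued in the pairs $12$, $34$, $56$. With
$Z_{ab}=z_a-z_b-\theta_a\theta_b$, one has
\begin{equation}
\label{schottky}
\begin{split}
\psi[0]&={\rm const}\,\prod_{I=1}^3\frac{d\hat t_I}{\hat t_I^{\,2}}
\left(\frac{\prod_{a=1}^6[dz_a|d\theta_a]}
{{\rm Vol}\,OSp(1|2)\ Z_{12}Z_{34}Z_{56}}+O(\hat t)\right),\\
e^{2\pi i\hO_{12}}&=\frac{Z_{13}Z_{24}}{Z_{14}Z_{23}}+O(\hat t),
\end{split}
\end{equation}
and similarly for $\hO_{13}$ and $\hO_{23}$. The corrections are power series
in the $\hat t_I$. These are the leading terms of the super Schottky formulas
\cite{DV,MPRS}. They express factorization on the NS ground state
(\cite{W13}, \cite[Theorem C]{FKP2}) onto the genus 0 measure \cite{CGV}.

\subsection{Main Steps of the Argument}

$\bullet$ {\sl A uniqueness property.} As in \cite{DFS}, which builds on an idea
of \cite{W13}, a form of weight 8 vanishing at the non-separating boundary gives
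a polynomial of degree 18 on nets of quadrics. We show that this polynomial is
determined by its values on nets spanned by three quadrics of rank 2. The form
is therefore determined by its leading term at three NS nodes. No
classification of invariants is needed.

\medskip\noindent
$\bullet$ {\sl The Berezin integral at three nodes.} In a suitable gauge, only one
entry of $\hO$ in (\ref{schottky}) depends on the odd moduli. The integral over
them becomes a Legendre operator acting on the bosonic measure.

\medskip\noindent
$\bullet$ {\sl Matching with $\tet$-constants.} The leading terms of $\cA$, $\cD$,
$\cB$ and $\Psi_{18}$ follow from the $\tet$-series. They fix the coefficients
in (\ref{main}).

\medskip\noindent
$\bullet$ {\sl Moments of the Schottky form.} In genus 4, the highest non-zero
moment of the Schottky form against the GSO sum would be a modular form with
more zeros than its weight permits.

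\medskip

Section \S2 collects the classical facts which we need. The Berezin integral is
carried out in \S3. In \S4 we deduce (\ref{main}) from three statements, whose
proofs occupy \S5. Equations (\ref{four}) and (\ref{cutoff}) are proved in
\S6, and the singularities of the measure are described in \S7.

\section{Genus 3 Riemann Surfaces}

\subsection{$\tet$-constants and the bosonic measure}

For $\delta=(\delta'|\delta'')$ with $\delta',\delta''\in\{0,\frac12\}^3$, we set
\begin{equation}
\tet[\delta](z,\Omega)=\sum_{n\in{\bf Z}^3+\delta'}
\exp\{i\pi n\Omega n+2\pi i\,n(z+\delta'')\},\qquad
\tet[\delta]=\tet[\delta](0,\Omega).
\end{equation}
A family $F[\delta]$, indexed by the even spin structures, is said to have
{\sl weight $k$} if
$F[\tilde\delta](\tilde\Omega)=\det(C\Omega+D)^kF[\delta](\Omega)$, with no
phase. Thus $\tet[\delta]^8$ has weight 4 and $\Psi_{18}$ has weight 18. The
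locus $\Psi_{18}\neq0$ consists exactly of the period matrices of smooth
non-hyperelliptic surfaces, that is, of smooth plane quartics \cite{Ig1}.

In any genus, the chiral bosonic measure $d\mu_B$ has weight $-13$ and has no
zeros or poles on Teichm\"uller space. At a non-separating node it behaves as
$dq/q^2$, with $q=e^{2\pi i\Omega_{hh}}$. In genus 3 it is given by
\cite{BKMP}
\begin{equation}
\label{bos}
d\mu_B=\Psi_{18}^{-1/2}\prod_{I\le J}d\Omega_{IJ}.
\end{equation}

\subsection{Invariants of ternary quartics}

We identify a symmetric tensor $S$ with the quartic
$S_{IJKL}x_Ix_Jx_Kx_L$. Its cubic invariant and its catalecticant are
\begin{align}
\cA(S)&=\tfrac16\,\epsilon^{I_1I_2I_3}\epsilon^{J_1J_2J_3}
\epsilon^{K_1K_2K_3}\epsilon^{L_1L_2L_3}\prod_{i=1}^3S_{I_iJ_iK_iL_i}
=S_{1111}S_{2222}S_{3333}+\cdots,\label{Adef}\\
\cD(S)&=\det\big(S_{IJKL}\big),\qquad IJ,\,KL\in\{11,22,33,23,13,12\}.
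\end{align}
Now let $P_{IJK}=S_{IJKL}x_L$, and abbreviate
\begin{gather*}
a=P_{111},\quad b=P_{222},\quad c=P_{333},\quad m=P_{123},\\
a_J=P_{11J},\quad b_J=P_{22J},\quad c_J=P_{33J}.
\end{gather*}
These abbreviations are used only in the next formula. The Clebsch covariant
$\cK(x)$ is the Aronhold invariant of the cubic $P$ \cite{Dol,DK},
\begin{equation}
\label{aron}
\begin{split}
\cK={}&abcm-(bca_2a_3+cab_1b_3+abc_1c_2)\\
&-m(ab_3c_2+bc_1a_3+ca_2b_1)-m^4+2m^2(b_1c_1+c_2a_2+a_3b_3)\\
&+ab_1c_2^2+ac_1b_3^2+ba_2c_1^2+bc_2a_3^2+cb_3a_2^2+ca_3b_1^2\\
&-3m(a_2b_3c_1+a_3b_1c_2)-(b_1^2c_1^2+c_2^2a_2^2+a_3^2b_3^2)\\
&+c_2a_2a_3b_3+a_3b_3b_1c_1+b_1c_1c_2a_2 .
\end{split}
\end{equation}
It is again a quartic in $x$, and we define
\begin{equation}
\cB(S)=\cA(\cK).
\end{equation}

A modular transformation changes $\ln\tet[\delta](z)$ by a polynomial of degree
2 in $z$. Hence (\ref{S}) transforms as a tensor under $C\Omega+D$, and an
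invariant of degree $d$ in $S$ has weight $4d/3$. The weights of
$\cA,\cD,\cB$ are $4,8,16$, and both terms of $\Xi[\delta]$ have weight 8.

The use of $S$ and $\cK$ is suggested by the theory of the Scorza quartic
\cite{DK}, and by its expression through $\tet$-constants \cite{FI}. No result
of that theory is needed below.

\subsection{Nets of quadrics}

A {\sl net} is a triple $Q=(Q_1,Q_2,Q_3)$ of symmetric $4\times4$ matrices. It
defines the quartic $f_Q(x)=\det\sum x_IQ_I$. We use the following classical
facts \cite{Bea,Giz,PSV}, which are also the basis of \cite{DFS}.

\begin{itemize}
\item If $f_Q$ is smooth, then $Q$ determines an even spin structure on it.
Every even spin structure on every smooth quartic arises in this way.
\item The discriminant of $f_Q$ is $I_{30}^2I_{48}$, where $I_{30}$ and
$I_{48}$ are irreducible invariants of degrees 30 and 48. A generic zero of
either factor gives a generic quartic with one node.
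\item If the three quadrics meet in eight distinct points of ${\bf P}^3$, then
$I_{48}(Q)\neq0$.
\end{itemize}

Let $\varpi(Q)$ be the determinant of the $A$-periods of the three
differentials $x_I(x_1dx_2-x_2dx_1)/\p_3f_Q$. If $F$ has weight $k$, then
\begin{equation}
\label{flat}
F^\flat(Q)=\varpi(Q)^{-k}\,F[\delta](\Omega)
\end{equation}
is independent of the homology basis. It is invariant under $SL(3)\times SL(4)$
and homogeneous of degree $12k$. Suppose that $f_Q$ tends to an irreducible
nodal quartic, and that the vanishing cycles are among the $A$-cycles. Then
$\varpi$ has a finite non-zero limit, since the three differentials remain a
basis of sections of the dualizing sheaf.

\subsection{Surfaces with three nodes}

For $\{I,J,K\}=\{1,2,3\}$, we introduce the variables
\begin{equation}
t_I=e^{i\pi\Omega_{II}},\qquad T_I=2t_I,\qquad T=T_1T_2T_3,\qquad
X_K=e^{2\pi i\Omega_{IJ}},\qquad c_K=\frac{1+X_K}{1-X_K}.
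\end{equation}
Consider the symmetric matrix with unit diagonal and $IJ$ entry $c_K$. Its
determinant and its cofactors are
\begin{equation}
G=1-c_1^2-c_2^2-c_3^2+2c_1c_2c_3,\qquad
\Gamma_{II}=1-c_I^2,\qquad \Gamma_{IJ}=c_Ic_J-c_K .
\end{equation}
We also set
\begin{equation}
\Pi=\Gamma_{11}\Gamma_{22}\Gamma_{33},\qquad W=2(1-c_1c_2c_3).
\end{equation}
These quantities satisfy
\begin{equation}
\label{cof}
\det\Gamma=G^2,\quad\ \Gamma_{II}\Gamma_{JJ}-\Gamma_{IJ}^2=G,\quad\
{\rm tr}\,\Gamma=G+W,\quad\ \frac{(X_K-1)^2}{X_K}=-\frac4{\Gamma_{KK}} .
\end{equation}
The symbol $O(t)$ will denote a function which is holomorphic near
$t_1=t_2=t_3=0$, for generic $c_K$, and vanishes there.

A generic rational curve with three nodes is a plane quartic. If the nodes are
placed at the coordinate points, its equation is
\begin{equation}
\label{tri}
f_M(x)=\sum_{I,J}M_{IJ}\,\frac{(x_1x_2x_3)^2}{x_Ix_J}
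\end{equation}
for a symmetric matrix $M$. Conversely, for generic $M$ this is the Cremona
transform of a generic conic, so it is irreducible with exactly three nodes.
The non-zero components of $f_M$ are $f_{2233}=M_{11}/6$, $f_{1123}=M_{23}/6$,
and their permutations. For such a tensor, (\ref{Adef}) reduces to
$6f_{2233}f_{1133}f_{1122}+12\sum_{\rm cyc}f_{2233}f_{1123}^2
-12f_{1123}f_{1223}f_{1233}$. Therefore
\begin{equation}
\label{Atri}
36\,\cA(f_M)=2M_{11}M_{22}M_{33}+\sum_{\rm cyc}M_{11}M_{23}^2-\det M .
\end{equation}

\section{The Chiral Measure at Three Neveu-Schwarz Nodes}

We now integrate (\ref{schottky}) over the odd moduli at fixed $\hO$. Where
$G\ne0$, the $\hat t_I$ and $\hat X_K$ are good even coordinates up to and
including $\hat t=0$, as the Jacobian computed below shows. The terms
$O(\hat t)$ in (\ref{schottky}) therefore contribute only at relative order
$O(t)$, and it is enough to work on the super sphere.

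\subsection{The Berezin integral}

We use $OSp(1|2)$ to set $(z_5|\theta_5)=(0|0)$ and
$(z_6|\theta_6)=(\infty|0)$. This removes the invariant measure
$[dz_5|d\theta_5][dz_6|d\theta_6]/Z_{56}$ and leaves the group of dilations.
Then $\hat X_2=z_1/z_2$ and $\hat X_1=z_3/z_4$ contain no odd variables. With
$z_{ab}=z_a-z_b$ and $X_3=e^y=z_{13}z_{24}/(z_{14}z_{23})$, we have
\begin{equation}
\ln\hat X_3=y+n,\qquad
n=-\frac{\theta_1\theta_3}{z_{13}}-\frac{\theta_2\theta_4}{z_{24}}
+\frac{\theta_1\theta_4}{z_{14}}+\frac{\theta_2\theta_3}{z_{23}} .
\end{equation}
Clearly $\theta_1\theta_2\,n=\theta_3\theta_4\,n=0$. Since
$z_{13}z_{24}-z_{14}z_{23}=z_{12}z_{34}$, we also have
\begin{equation}
\frac{n^2}2=\theta_1\theta_2\theta_3\theta_4
\Big(\frac1{z_{14}z_{23}}-\frac1{z_{13}z_{24}}\Big)
=\frac{\theta_1\theta_2\theta_3\theta_4}{z_{12}z_{34}}\,\frac{(X_3-1)^2}{X_3}.
\end{equation}
For any test function $F(\hat X_1,\hat X_2,\hat X_3)$, it follows that
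\begin{equation}
\label{ber}
\int d^4\theta\,\frac{F(\hat X)}{Z_{12}Z_{34}}
=\frac1{z_{12}^2z_{34}^2}\Big(F+\frac{(X_3-1)^2}{X_3}\,\p_y^2F\Big)
=\frac{(1+{\cal L})F}{z_{12}^2z_{34}^2}.
\end{equation}
In the last step we used (\ref{cof}) and $\p_y=\frac12(c_3^2-1)\p_{c_3}$, and
introduced the Legendre operator
\begin{equation}
{\cal L}=\p_{c_3}\,(c_3^2-1)\,\p_{c_3}.
\end{equation}

\subsection{The leading term}

We fix the dilations by writing
\begin{equation}
z_1=r(c_2-1),\qquad z_2=r(c_2+1),\qquad z_3=c_1-1,\qquad z_4=c_1+1 .
\end{equation}
Modulo dilations, the measure $d^4z/(z_{12}z_{34})^2$ is a constant multiple of
$dc_1\,dc_2\,dr/r$. The remaining cross ratio is given by
\begin{equation}
c_3=c_1c_2+\tfrac12\big(r\,\Gamma_{22}+r^{-1}\Gamma_{11}\big),\qquad
(r\p_rc_3)^2=\Gamma_{12}^2-\Gamma_{11}\Gamma_{22}=-G .
\end{equation}
The measure is thus a constant multiple of $G^{-1/2}d^3c$. As ${\cal L}$ is
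formally self-adjoint, (\ref{ber}) shows that the integral over the odd moduli
at fixed $\hat X$ is proportional to $d^3c\,(1+{\cal L})G^{-1/2}$. Using
$\p_{c_3}G=2\Gamma_{12}$ and (\ref{cof}), we find
\begin{equation}
{\cal L}\,G^{-1/2}=\p_{c_3}\Big(\frac{\Gamma_{33}\Gamma_{12}}{G^{3/2}}\Big)
=-\frac{2c_3\Gamma_{12}+\Gamma_{33}}{G^{3/2}}
-\frac{3\,\Gamma_{33}\Gamma_{12}^2}{G^{5/2}}
=\frac{W}{G^{3/2}}-\frac{3\,\Pi}{G^{5/2}} .
\end{equation}
We conclude that
\begin{equation}
\label{R}
d\mu[0]={\rm const}\,\prod_I\frac{dt_I}{t_I^2}\ \frac{d^3c}{G^{1/2}}\,
\big(R+O(t)\big),\qquad R=1+\frac WG-\frac{3\,\Pi}{G^2}.
\end{equation}
Although our gauge singled out the third handle, $R$ is symmetric in
$c_1,c_2,c_3$, as it must be.

\section{The Chiral Measure via $\tet$-Constants}

\subsection{Admissible forms}

We call a family $F[\delta]$ of weight 8 {\sl admissible} if it is holomorphic
where $\Psi_{18}\ne0$, and if each $F[\delta]$ tends to $0$ as
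$\Omega_{33}\to i\infty$, uniformly near generic values of the other entries.

The ratio $d\mu[\delta]/d\mu_B$ is admissible, as was already shown in
\cite{DFS}. Indeed, its weight is $-5+13$ by (P1). It is holomorphic where
$\Psi_{18}\neq0$ by (P2), since the $\Omega_{IJ}$ are local coordinates there.
By (P3), it is $O(t_3)$ at an NS node and $O(q)$ at a Ramond node, because
$d\mu_B\sim dq/q^2\sim dt_3/t_3^3$.

\medskip
The following three statements are proved in \S5.

\medskip\noindent
{\bf (A)} {\sl Both terms of $\Xi[\delta]$ in (\ref{main}) are admissible.}

\medskip\noindent
{\bf (B)} {\sl For $\delta=0$, up to factors $1+O(t)$,}
\begin{equation}
\label{lead}
\begin{aligned}
\cA&=T, & 36\,\cB&=-\frac{64\,T^6}{\Pi^3}\,(5\Pi-WG-2G^2),\\
\cD&=-\frac{8\,T^3}{\Pi},\qquad & \Psi_{18}&=2^{26}\,\frac{T^4\,G}{\Pi^2}.
\end{aligned}
\end{equation}

\noindent
{\bf (C)} {\sl If $F$ is admissible and $F[0]=T\cdot O(t)$, then $F[\delta]=0$
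for all $\delta$.}

\subsection{The final formula}

By (\ref{bos}) and (B), the leading term of $d\mu_B$ is a constant multiple of
$G^{-1/2}d^3c\prod_I dt_I/t_I^3$. Comparing with (\ref{R}), we obtain, for some
constant $\kappa\neq0$,
\begin{equation}
\label{true}
d\mu[0]/d\mu_B=-\kappa\,T\,\big(R+O(t)\big).
\end{equation}
On the other hand, $\tet[0]=1+O(t)$, and (B) gives to leading order
\begin{equation}
2^{44}\,\frac{\cD^3}{\Psi_{18}^2}=-\frac{2\,T\,\Pi}{G^2},\qquad
2^{44}\,\frac{18\,\cB\,\cD}{\Psi_{18}^2}=T\,\frac{5\Pi-WG-2G^2}{G^2}.
\end{equation}
Adding $\cA=T$ to these two terms, we find
\begin{equation}
\label{Xilead}
\Xi[0]=T\Big(\frac{3\,\Pi}{G^2}-\frac WG-1+O(t)\Big)=-T\,\big(R+O(t)\big).
\end{equation}
By (A), the difference $d\mu[\delta]/d\mu_B-\kappa\,\Xi[\delta]$ is admissible.
By (\ref{true}), (\ref{Xilead}) and (C), it vanishes identically. This proves
(\ref{main}).

The matching also checks the calculation. The same polynomial $W$ arises from
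the Berezin integral of \S3 and, independently, from the invariant $\cB$.

\subsection{Relation with genus 2 and with the Ansatz}

In genus $h$, let $\cA_h$ be the contraction of $h$ copies of $S$ with four
$\epsilon$ symbols, divided by $h!$. Then $\tet[\delta]^8\cA_h$ has weight 8.
It is holomorphic for $h\le4$, since $\tet[\delta]^2S$ is holomorphic. On block
diagonal period matrices $S$ is a direct sum, so $\tet[\delta]^8\cA_h$
factorizes. For $h=1$ and $\delta=0$, it is a cusp form of weight 8 with
leading term $2t$, and hence equals $2\,\tet[0]^4\eta^{12}$.

In genus 2 and 3, a holomorphic form of weight 8 with this factorization is
unique \cite{CDG,DG}. Hence $\tet[\delta]^8\cA$ is a multiple of the Ansatz of
\cite{CDG}, and the genus 2 result of \cite{DP} may be written as
\begin{equation}
\Xi_6[\delta]={\rm const}\cdot\tet[\delta]^4
\big(S_{1111}S_{2222}-4S_{1112}S_{1222}+3S_{1122}^2\big).
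\end{equation}

\section{Degenerations -- Proofs of (A), (B) and (C)}

\subsection{One node: proof of (A)}

Only the limit $q=t_3^2\to0$ needs to be examined. Sixteen even characteristics
have $\delta_3'=\frac12$. For generic values of the other entries of $\Omega$,
their $\tet$-constants are of exact order $q^{1/8}$, while the other twenty
have non-zero limits. Thus $\Psi_{18}$ is of exact order $q^2$.

If $\delta_3'=\frac12$, then $q^{-1/8}\tet[\delta](z)$ has a limit which does
not vanish at $z=0$, so $S$ is bounded. The two terms of $\Xi[\delta]$ are
$O(q)$ and $O(q^{5-4})$.

If $\delta_3'=0$, the limit of $\tet[\delta](z)$ is independent of $z_3$. Every
component of $S$ carrying the index 3 is then $O(t_3)$. Hence $\cA=O(t_3)$.
Three rows of the catalecticant are $O(t_3)$, so $\cD=O(t_3^3)$. Each monomial
of (\ref{aron}) carries the index 3 four times, and therefore in at least two
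of its factors. This gives $\cK=O(t_3^2)$ and $\cB=O(t_3^6)$. The second term
of $\Xi[\delta]$ is thus $O(t_3^{9-8})$, and (A) follows.

\subsection{Three nodes: proof of (B)}

\subsubsection{The tensor $S$}

Let $w=2\pi iz$, let $\sigma_I=\pm1$, and set $e_K=\sigma_I\sigma_J$, so that
$e_1e_2=e_3$ and cyclically. Define
\begin{equation}
m_K=X_K^{e_K}-1=\alpha_K(1-e_Kc_K),\qquad \alpha_K=-2/\Gamma_{KK}.
\end{equation}
The terms of $\ln\tet[0](z)$ which are at most linear in each $t_I$ are
\begin{equation}
\begin{split}
&\sum_It_I\sum_{\sigma_I}e^{\sigma_Iw_I}
+\sum_{I<J}t_It_J\sum_{\sigma_I,\sigma_J}m_K\,e^{\sigma_Iw_I+\sigma_Jw_J}\\
&\qquad+t_1t_2t_3\sum_\sigma(m_1m_2+m_2m_3+m_3m_1+m_1m_2m_3)\,e^{\sigma\cdot w}.
\end{split}
\end{equation}
The coefficient of $e_1$ in the last bracket is
\begin{equation}
\alpha_1\alpha_2\alpha_3\Big[(1+\alpha_1^{-1})\,c_2c_3
-(1+\alpha_2^{-1}+\alpha_3^{-1})\,c_1\Big]
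=-\frac{4}{\Pi}\,\Gamma_{12}\Gamma_{13}.
\end{equation}
Moreover, any term of $\ln\tet[0](z)$ which depends on $w_I$ is divisible by
$t_I$. Up to factors $1+O(t)$, we therefore have
\begin{equation}
\label{Slead}
\begin{aligned}
S_{IIII}&=T_I, & S_{IIIJ}&=-T_IT_J\,\alpha_Kc_K,\\
S_{IIJJ}&=T_IT_J\,\alpha_K,\qquad & S_{IIJK}&=-4\,T\,\Gamma_{IJ}\Gamma_{IK}/\Pi .
\end{aligned}
\end{equation}

\subsubsection{The invariants $\cA$, $\cD$ and $\cB$}

Each monomial of $\cA$ is divisible by $T$, and only
$S_{1111}S_{2222}S_{3333}$ has total degree 3 in $t$. This gives the first
relation in (\ref{lead}).

In $\cD$, divide the row $II$ by $T_I$ and the row $IJ$ by $T_IT_J$. At $t=0$
the resulting matrix is triangular, with diagonal
$1,1,1,\alpha_1,\alpha_2,\alpha_3$. The leading term of $\cD$ is thus
$T^3\alpha_1\alpha_2\alpha_3=-8T^3/\Pi$.

By the index count of \S5.1, $\cK$ is divisible by $T^2$. By (\ref{Slead}), only
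the first line of (\ref{aron}) has total degree 6 in $t$. Inserting
$P_{III}=T_Ix_I$ and $P_{IIJ}=T_IT_J\alpha_K(x_J-c_Kx_I)$, and using
$\alpha_2\alpha_3=4\Gamma_{11}/\Pi$, we obtain the leading term
\begin{equation}
\cK=-\frac{4T^2}{\Pi}\sum_{\rm cyc}\Big[\Gamma_{12}\Gamma_{13}\,x_1^2x_2x_3
+\Gamma_{11}\,x_2x_3(x_2-c_3x_1)(x_3-c_2x_1)\Big].
\end{equation}
In the sum, the coefficient of $x_2^2x_3^2$ is $\Gamma_{11}$. The coefficient
of $x_1^2x_2x_3$ is
\begin{equation}
\Gamma_{12}\Gamma_{13}+c_2c_3\Gamma_{11}-c_1(\Gamma_{22}+\Gamma_{33})
=2\,\Gamma_{23}.
\end{equation}
Hence $\cK=-(4T^2/\Pi)f_\Gamma$ to leading order, in the notation of
(\ref{tri}). By (\ref{Atri}) and (\ref{cof}),
\begin{equation}
36\,\cA(f_\Gamma)=2\Pi+\big(3\Pi-G(G+W)\big)-G^2=5\Pi-WG-2G^2 .
\end{equation}
This gives the relation for $\cB$.

\subsubsection{The form $\Psi_{18}$}

We group the 36 factors according to $\delta'$ and keep the leading terms.

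\begin{itemize}
\item The eight factors with $\delta'=0$ tend to 1.
\item If only $\delta'_I$ is non-zero, there are four factors $2t_I^{1/4}$. The
three choices of $I$ contribute $2^{12}t_1t_2t_3$.
\item If only $\delta'_K$ vanishes, there are four factors. Their product is
$16\,t_It_J(X_K-1)^2/X_K=-64\,t_It_J/\Gamma_{KK}$. The three choices of $K$
contribute $-2^{18}(t_1t_2t_3)^2/\Pi$.
\item For $\delta'=(\frac12,\frac12,\frac12)$, put $p_0=(X_1X_2X_3)^{1/4}$ and
$p_K=(X_K/X_IX_J)^{1/4}$. The four factors have the product
$-16\,t_1t_2t_3\,H$, where $H=\prod(p_0\pm p_1\pm p_2\pm p_3)$ is taken over
the choices with an even number of minus signs.
\end{itemize}
Expanding $H$ and substituting $X_K=(c_K-1)/(c_K+1)$, we find
\begin{equation}
H=X_1X_2X_3+\sum_K\Big(\frac{X_K}{X_IX_J}-2X_K-\frac2{X_K}\Big)+8
=\frac{16\,G}{\Pi}.
\end{equation}
Altogether, the leading term of $\Psi_{18}$ is
$2^{38}(t_1t_2t_3)^4G/\Pi^2=2^{26}T^4G/\Pi^2$. This completes the proof of (B).

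\subsection{Proof of the uniqueness property (C)}

\subsubsection{Reduction to a polynomial}

This step follows \cite{DFS}. If $F$ is admissible, then $F^\flat$ is
holomorphic where $I_{30}I_{48}\neq0$, and tends to zero at the generic points
of both divisors. By the Riemann and Hartogs extension theorems it is entire.
Being homogeneous of degree 96, it is a polynomial, and
\begin{equation}
F^\flat=I_{30}\,I_{48}\,P,
\end{equation}
where $P$ is an invariant of degree 18. We denote by $P_0$ the invariant
obtained in this way from the admissible form $\tet[\delta]^8\cA$.

In the same way, $(\tet[\delta]^8)^\flat$ is a polynomial of degree 48. It has
no zeros outside $I_{30}I_{48}=0$, so it is a non-zero multiple of $I_{48}$.

\subsubsection{Nets spanned by three quadrics of rank 2}

Let $Q^0$ be the net with $Q^0_I=u_Iv_I^t+v_Iu_I^t$, for generic vectors
$u_I,v_I\in{\bf C}^4$. We claim that $P(Q^0)=0$ if $F[0]=T\cdot O(t)$.

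Write $\sum x_IQ_I^0=UNU^t$, where $U$ is the $4\times6$ matrix of the six
vectors, and $N$ is block diagonal with blocks
$x_I\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Let the rows of
the $2\times6$ matrix $V$ span the kernel of $U$. Jacobi's formula for
complementary minors gives
\begin{equation}
f_{Q^0}\ \propto\ \det N\,\det(VN^{-1}V^t)\ \propto\
(x_1x_2x_3)^2\det\Big(\sum_I\frac{R_I}{x_I}\Big),
\end{equation}
where the $R_I$ are generic symmetric $2\times2$ matrices. So $f_{Q^0}$ is a
generic quartic of the form (\ref{tri}).

Let $Q\to Q^0$ through nets with smooth $f_Q$, and take the three vanishing
cycles as $A$-cycles. Then $t_I\to0$, and the $c_K$ tend to generic values.
Three generic pairs of planes meet in eight distinct points, so
$I_{48}(Q^0)\ne0$. Hence $\tet[\delta]$ does not tend to zero, which forces
$\delta'=0$. After shifts $\Omega_{II}\to\Omega_{II}+1$, we may assume that
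$\delta=0$. Then, by (B),
\begin{equation}
P(Q)=P_0(Q)\,\frac{F[0]}{\tet[0]^8\cA}=P_0(Q)\cdot O(t)\ \longrightarrow\ 0,
\end{equation}
which proves the claim.

\subsubsection{Ten planes}

The quadrics of rank at most 2 form an irreducible variety $Y\subset{\bf P}^9$
of dimension 6 and degree 10, which lies in no hyperplane \cite{Dol}. Let $E$ be
a generic four-dimensional vector space of quadrics. Then ${\bf P}(E)$ meets $Y$
in ten points. Any four of them are linearly independent, by the general
position theorem \cite[Ch.~III, \S1]{ACGH} applied to a generic curve section
of $Y$.

Since $P$ is $SL(3)$ invariant of degree 18, its restriction to nets contained
in $E$ is a form of degree 6 in $Q_1\wedge Q_2\wedge Q_3$. It is thus a sextic on
the dual space ${\bf P}(E^*)$. In that space the ten points become ten planes, no
four of which meet. By the claim, the sextic vanishes wherever three of the
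planes meet.

A line common to two planes contains eight such points, so the sextic vanishes
on it. Each plane contains nine such lines, so the sextic vanishes on each
plane. A sextic which vanishes on ten planes is zero. As $E$ is generic, $P=0$,
and (C) is proved.

\section{The GSO Sum and the Cosmological Constant}

By (P1), the $\psi[\delta]$ are permuted without phases, and the GSO projection
is their sum with equal coefficients. In this section $h=3$ or $4$. Only
(P1)--(P3) are used.

\subsection{The GSO sum as a differential operator}

Let $U$ be a small open set of Teichm\"uller space, with coordinates $x$. For
each $\delta$, extend $x$ in any way to coordinates $(x|\zeta)$ on supermoduli
space. If $F$ is a holomorphic function on Siegel space, Taylor expansion in
the nilpotent matrix $\hO-\Omega(x)$ gives
\begin{equation}
\label{L}
L(F)\equiv\sum_\delta\int d^{2h-2}\zeta\ \psi[\delta]\,F(\hO)
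=\sum_{|\alpha|\le h-1}a_\alpha(x)\,(\p^\alpha F)(\Omega(x))\ d^{3h-3}x .
\end{equation}
By (P2), the $a_\alpha$ are holomorphic on all of $U$, even at the zeros of the
$\tet$-constants, since $h-1\le10$.

We write $L\simeq L'$ if $L(F)-L'(F)$ is the exterior derivative of a form
which, like (\ref{L}), is a finite combination of derivatives of $F$ with
holomorphic coefficients. A change of coordinates alters a Berezin integral by
a total derivative, so the class of $L$ does not depend on the choice of
$(x|\zeta)$.

Away from the hyperelliptic locus, the period map is an immersion. For $h=4$ we
may then choose coordinates $(x,\nu)$ on Siegel space in which the image of $U$
is $\nu=0$. Integration by parts gives
\begin{equation}
\label{normal}
L(F)\simeq\sum_{k=0}^{3}b_k(x)\,(\p_\nu^kF)(x,0)\ d^{3h-3}x .
\end{equation}
If $a_{\gamma,k}$ denotes the coefficient of $\p_x^\gamma\p_\nu^kF$ in $L$, then
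$b_k=\sum_\gamma(-\p_x)^\gamma a_{\gamma,k}$. This expression is holomorphic,
and it vanishes on total derivatives. The $b_k$ are therefore uniquely
determined by the class of $L$. For $h=3$ there is no $\nu$, and only $b_0$
occurs.

\subsection{Vanishing of the GSO sum}

We show that {\sl $L\simeq0$ away from the hyperelliptic locus}. For $h=3$ this
is the result of \cite{W15,DFS}. For $h=4$, we apply the slope argument used
for the Ansatz in \cite{Gr,SM} to the leading coefficient of $L$.

Let $J_8$ be the genus 4 Schottky form. It is a cusp form of weight 8, whose
divisor is the closure of the Jacobian locus, with multiplicity one \cite{Ig2}.
Suppose that $L\not\simeq0$, and let $k$ be the largest integer for which the
operator $F\mapsto L(J_8^kF)$ is not equivalent to zero. Then
\begin{equation}
\label{sigma}
L(J_8^kF)\simeq F(\Omega(x))\,\omega,\qquad
\omega=k!\,b_k\,(\p_\nu J_8)^k\,d^{3h-3}x .
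\end{equation}
For $h=3$ we take $k=0$ and omit $J_8$. By the uniqueness of (\ref{normal}),
$\omega$ is a well-defined non-zero holomorphic form on the non-hyperelliptic
part of Teichm\"uller space. By (P1) its weight is $8k-5$. Thus
$\omega/d\mu_B$ is a holomorphic section of $\lambda^{8(k+1)}$, where $\lambda$
is the Hodge line bundle.

Near a generic surface with one non-separating node, $q$ and $3h-4$ of the other
entries of $\Omega$ are local coordinates. We take the corresponding entries of
$\hO$ as even moduli, and apply (\ref{sigma}) to functions $F$ of these entries
alone. This gives
\begin{equation}
\omega=\sum_\delta\int d^{2h-2}\zeta\ \psi[\delta]\,J_8(\hO)^k .
\end{equation}
Since $J_8$ is a cusp form, (P3) shows that $J_8(\hO)/q$ is holomorphic. Again
by (P3), each term of the sum is $O(|q|^{k-1/2})\,dq/q$. But the sum is single
valued in $q$, so it is $O(q^k)\,dq/q$. Hence $\omega/d\mu_B$ vanishes to order
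at least $k+1$ along the divisor of irreducible nodal curves.

Now restrict $\omega/d\mu_B$ to a generic pencil of canonical curves, as in
\cite{HM}. These are plane quartics for $h=3$, and curves of bidegree $(3,3)$ on
${\bf P}^1\times{\bf P}^1$ for $h=4$. No member is hyperelliptic, and the
singular members are irreducible with one node. There are 27 singular members
for $h=3$ and 34 for $h=4$, while $\lambda$ has degree $h$. We obtain a section
of a line bundle of degree $24(k+1)$ or $32(k+1)$, with at least $27(k+1)$ or
$34(k+1)$ zeros respectively. It must vanish. Since a generic curve lies on
such a pencil, $\omega=0$, which is a contradiction.

Finally, if the even moduli are chosen to be $x(\hO)$, then $L$ is already of
the form (\ref{normal}), without any integration by parts. This proves
(\ref{four}).

\subsection{Absence of a hyperelliptic contact term}

In (\ref{cutoff}), a smooth function $\Phi$ is evaluated on $\hO$ and its
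conjugate by Taylor expansion. The integrand is smooth by (P2), and has compact
support in moduli space by the assumption on $\rho$. Using a partition of unity
on Siegel space, it suffices to prove the vanishing of
\begin{equation}
\label{Lam}
\Lambda(\Phi)=\int_U\sum_{\alpha,\beta}a_\alpha\,\bar a_\beta\,
(\p^\alpha\bar\p^\beta\Phi)(\Omega(x))\ |d^{3h-3}x|^2
\end{equation}
whenever the support of $\Phi$ has compact inverse image in $U$. If $U$ contains
no hyperelliptic surface, then $L\simeq0$ makes the integrand a total
derivative, because $\bar a_\beta$ is antiholomorphic. Hence $\Lambda(\Phi)=0$.

Now let $U$ be centered at a hyperelliptic surface. The hyperelliptic
involution $\iota$ acts on $U$, and its fixed points form the hyperelliptic
locus. The period map embeds $U/\iota$ in Siegel space \cite{OS}. Choose a
coordinate $\varepsilon$ on $U$ which is odd under $\iota$. Then
$\varepsilon^2=g(\Omega)$ for some holomorphic function $g$, and the
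hyperelliptic locus lies in $\varepsilon=0$.

By the previous case, $\Lambda$ vanishes on functions supported away from
$g=0$. As $\Lambda$ involves finitely many derivatives, approximation gives
$\Lambda(|g|^{2s}\Phi)=0$ for large ${\rm Re}\,s$. Each term in which a
holomorphic derivative acts on $g^s$ carries a factor $s$, and the same is true
for antiholomorphic derivatives acting on $\bar g^s$. With $N=2h-2$, we obtain
\begin{equation}
0=\int_U|\varepsilon|^{4s}\Big(\phi_0
+s\,\frac{\phi_1}{\varepsilon^N}+s\,\frac{\phi_2}{\bar\varepsilon^N}
+s^2\,\frac{\phi_3}{|\varepsilon|^{2N}}\Big).
\end{equation}
Here $\phi_0$ is the integrand of (\ref{Lam}), and $\phi_1,\phi_2,\phi_3$ are
smooth densities of compact support, polynomial in $s$.

We continue this identity to $s=0$. The poles are found by expanding the
$\phi_i$ in $\varepsilon,\bar\varepsilon$ and integrating over the phase of
$\varepsilon$. The integrals containing $\phi_1$ and $\phi_2$ are regular at
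$s=0$, and the one containing $\phi_3$ has at most a simple pole. In view of
their prefactors $s$ and $s^2$, all three drop out, leaving $\Lambda(\Phi)=0$.

This proves (\ref{cutoff}). The argument used only that the $\bar a_\beta$ are
antiholomorphic. It therefore applies also to the heterotic strings, for which
the second chiral half is $d\mu_B$ times a lattice $\tet$-series of weight 8.

\section{Singularities of the Three-Loop Measure}

The behavior at a non-separating node was found in \S5.1. The tachyon pole
$dt/t^2$ occurs in the NS sector only, and the Ramond sector has at most the
massless pole $dq/q$. Two other loci remain to be described.

\subsection{The hyperelliptic locus}

There are two cases, according to which $\tet$-constant vanishes.

\begin{itemize}
\item At a generic zero of $\tet[\delta]$ itself, $S=O(\tet[\delta]^{-2})$. The
two terms of (\ref{main}) vanish to orders at least $8-6$ and $40-36-2$. Hence
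$\Xi[\delta]=O(\tet[\delta]^2)$.

\item At a generic zero of another even $\tet$-constant $\tet[\gamma]$, the pole
of (\ref{main}) is at most $\tet[\gamma]^{-2}$. For $\delta=0$ and $t\to0$ this
locus becomes $G=0$, and the term $-3\Pi/G^2$ in $R$ shows that the order is
exactly two. This holds along the whole locus, since hyperelliptic surfaces
with a non-singular even spin structure form an irreducible family.
\end{itemize}

Thus (\ref{main}) vanishes on one component of the hyperelliptic locus and has
a pole on the other, in agreement with \cite[Appendix C.4]{W15}. Neither
property was used in the derivation.

\subsection{Separating degenerations}

Let $(\Omega_{13},\Omega_{23})=s\,(r,1)$ and $s\to0$, with $r$ generic. Then
$c_1,c_2\to\infty$ with $c_1/c_2\to r$, and
\begin{equation}
\label{sep}
R\ \longrightarrow\ 1+\frac{2c_3\,r}{r^2-2c_3r+1}
-\frac{3(1-c_3^2)\,r^2}{(r^2-2c_3r+1)^2}.
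\end{equation}
Six $\tet$-constants vanish at $s=0$, so by (B) the function
$\Psi_{18}/(s^6T^4)$ is holomorphic and non-zero near $s=t=0$. The Laurent
coefficients of $\Xi[0]/T$ in $s$ are therefore holomorphic near $t=0$, and
(\ref{sep}) shows that the coefficient of $s^0$ depends on $r$. The ratio $r$
records the position of the node on the genus 2 component.

Consequently, {\sl the three-loop measure does not factorize pointwise} into the
one-loop and two-loop forms, although the first term of (\ref{main}) does. The
coefficients conjectured in \cite{DFS} were obtained from a regularized
factorization condition, which plays no role in our derivation. By (C), the
function $R$ determines the true coefficients, up to scale, in any basis of
invariants of nets. We have not converted (\ref{main}) to the basis of
\cite{DFS}, and make no claim about the numerical values proposed there.

\end{document}
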